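\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\PP{\mathbb P}
\def\T{\mathbb T}
\def\om{\overline{\mathcal M}}
\def\mk{\mathfrak}
\def\NS{\mathrm{NS}}
\def\ad{\mathrm{ad}\,}
\def\alg{\mathrm{alg}}
\def\inv{^{-1}}
\def\pf{\noindent{\bf Proof. }}
\def\v{\vskip 0.1in}

\begin{document}

\title{Virtual localization and algebraicity of Gromov-Witten invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
After a mirror map and a gauge transformation, the Gromov-Witten theory of a weak Fano manifold, or of the exceptional curves of a crepant contraction, is shown to be given by rational functions in all genera. Picard-Fuchs equations and a BCOV Feynman rule follow. Both are also obtained for Calabi-Yau complete intersections in weak Fano manifolds.
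\end{abstract}
\maketitle

The Gromov-Witten invariants of a projective manifold are collected in formal power series, and their definition does not say what kind of functions these are. Mirror symmetry predicts that they have an algebraic origin. In genus zero, a change of variables should turn the quantum connection into a Picard-Fuchs system (\cite{COGP}). In higher genus, the potentials should be Feynman sums with algebraic vertices (\cite{BCOV}), and so lie in one finitely generated ring (\cite{YY}). The first prediction was proved for semipositive toric complete intersections by Givental (\cite{G1}) and Lian-Liu-Yau (\cite{LLY}). Forms of the second were proved for local $\PP^2$ by Lho-Pandharipande (\cite{LP}) and Coates-Iritani (\cite{CI}), for toric Calabi-Yau threefolds by Fang-Liu-Zong (\cite{FLZ}), for the quintic by Chang-Guo-Li (\cite{CGL1}, \cite{CGL2}) and Guo-Janda-Ruan (\cite{GJR}), and for other one-parameter threefolds by Lei (\cite{Lei}). All these proofs start from an explicit presentation of the target.

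Virtual localization is due to Graber-Pandharipande (\cite{GP}) for varieties, and Chen-Li (\cite{CL}) developed it for symplectic manifolds. As an application, Chen and Li recomputed the invariants of the small resolution $W_k$ of $u_1^2+u_2^2+u_3^2+u_4^{2k}=0$. In genus $g\geq2$ the generating series is a multiple of the rational function $\sum_d d^{2g-3}q^d$. Rationality of this kind underlies the comparison of the two sides of a flop by Li-Ruan (\cite{LR}) and Lee-Lin-Wang (\cite{LLW}). Further local models have been treated one at a time, most recently in \cite{BM} and \cite{DSc}.

The goal of this paper is to prove such statements with no presentation of the target. Let $f:X\to S$ be a morphism from a projective manifold to a projective variety such that $-K_X$ is nef and big over $S$, and count the curves contracted by $f$. We show in Theorem \ref{thm_main} that {\em after one change of Novikov variables and one gauge transformation, the quantum connection and the Gromov-Witten classes of all genera, with arbitrary insertions, have rational functions as coefficients}. The poles lie on one fixed hypersurface. This covers every weak Fano manifold and every crepant birational contraction. For a Fano manifold the statement is clear by dimension; the content lies in the infinite series produced by curves with $c_1=0$. In Theorem \ref{thm_cy} we deduce the same statement, with algebraic functions, for Calabi-Yau complete intersections of nef divisors in weak Fano manifolds.

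These are existence theorems for projective targets. We do not construct a mirror family or compute the holomorphic ambiguity, and arbitrary compact Calabi-Yau manifolds remain out of reach.

The proof has three ingredients.
\begin{enumerate}
\item An all-genus localization formula. We follow Givental (\cite{G2}), Brown (\cite{Br}) and Coates-Givental-Tseng (\cite{CGT}), and give the argument in the generality that we need.
\item A normal form of Drinfeld-Sokolov type (\cite{DS}), based on hard Lefschetz. It recovers the theory of a fixed component from that of the ambient space without solving any differential equation.
\item An orbifold $W$ with $X$ as a fixed component, and a vector field on its quantum cohomology that contracts the Novikov variables of $W$ but not those of $X$. This is the main new idea.
\end{enumerate}
Extracting a fixed component from a master space with a degree bound is the strategy of \cite{CGL1}. Splitting quantum connections by eigenvalues is used in \cite{I} and \cite{KKPY}, and the blow-up in \S\ref{sec_cy} appears in \cite{FL}.

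There are four parts. Part I defines algebraic models and lists their consequences. Part II gives the localization formula. Part III shows that a model passes from a space to a fixed component. Part IV constructs $W$, proves the main theorem, and applies it to Calabi-Yau manifolds.

\vskip 0.2in
\begin{center}{\bf Part I. Preliminary}\end{center}

\section{Gromov-Witten classes}

\subsection{Notations}
An orbifold is a smooth Deligne-Mumford stack over $\C$ with projective coarse space. We use the Gromov-Witten theory of \cite{AGV} in the conventions of \cite{T}. Cohomology has complex coefficients, and the degree of a class is half its real (Chen-Ruan) degree. Odd classes are allowed, and Koszul signs are suppressed.

Let a torus act on an orbifold $W$, and fix an equivariant morphism from $W$ to a projective variety. A curve class is {\em admissible} if it is effective and contracted by this morphism. We count admissible classes only. The usual axioms still hold, since every component of an admissible curve is admissible.

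Let $H_W$ be the equivariant Chen-Ruan cohomology, with pairing $\eta$. In our cases the coarse spaces of the inertia components are projective manifolds, so $H_W$ has a homogeneous basis $\{\phi_a\}$ over the equivariant cohomology of a point. For $\tau=\sum\tau^a\phi_a$ set
$$
\Omega_{g,n}(a_1,\ldots,a_n)=\sum_{\beta,m}\frac{Q^\beta}{m!}\,
st_*\Big(\prod_{i\leq n}ev_i^*a_i\prod_{i>n}ev_i^*\tau\cap[\om_{g,n+m}(W,\beta)]^{vir}\Big),
$$
where $st$ is the stabilization map to $\om_{g,n}$. These classes form a cohomological field theory (CohFT), and $\Omega_{0,3}$ defines the quantum product $*$.

Let $\partial_a$ be the derivative of $\tau$ in the direction $a$. For a divisor class $p$, define $\partial^Q_pQ^\beta=(p\cdot\beta)Q^\beta$. The quantum connection consists of the operators $z\partial_a+a*$ and $z\partial_p^Q+p*$. Its fundamental solution $L=L(\tau,z)$ is given by
$$
\eta(La,b)=\eta(a,b)+\sum_{\beta,m}\frac{Q^\beta}{m!}\Big\langle a,\tau,\ldots,\tau,\frac b{z-\psi}\Big\rangle_{0,m+2,\beta}.
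$$
It satisfies $L1=1+\tau/z+O(z^{-2})$ and
\begin{equation}\label{eq_L}
z\partial_aL=L\circ(a*),\qquad (z\partial^Q_p+p)L=L\circ(p*).
\end{equation}

\subsection{Gauges and translations}
Let $\Omega$ be a CohFT with pairing $\eta$. A {\em gauge} $G(z)$ is an invertible, parity preserving linear map into its state space, with coefficients in power series in $z$. It is {\em unitary} if
$$
\eta^G(a,b):=\eta(G(-z)a,G(z)b)
$$
does not depend on $z$. In this case $G^*\Omega$ denotes the sum over stable graphs with $\Omega$ at the vertices, $G(-\psi_i)a_i$ on the legs, and
\begin{equation}\label{eq_edge}
\frac{\eta\inv-\big(G(-\psi)\otimes G(-\psi')\big)(\eta^G)\inv}{\psi+\psi'}
\end{equation}
on the edges. Up to the change of basis $G(0)$, this is Givental's $R$-matrix action. For a vector $v(z)$ divisible by $z$, with topologically nilpotent coefficients, the {\em translation} of $\Omega$ is
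$$
\Omega[v]_{g,n}(a_1,\ldots,a_n)=\sum_m\frac1{m!}\pi_*\Omega_{g,n+m}\big(a_1,\ldots,a_n,v(\psi_{n+1}),\ldots,v(\psi_{n+m})\big).
$$
We use the following facts (\cite[\S2]{PPZ}). Both $G^*\Omega$ and $\Omega[v]$ are CohFTs, with pairings $\eta^G$ and $\eta$. One has $(G_1G_2)^*=G_2^*G_1^*$. If $G1=1$ and $\Omega$ satisfies $\Omega_{g,n+1}(\ldots,1)=\pi^*\Omega_{g,n}$, then so does $G^*\Omega$.

\section{Algebraic models}\label{sec_model}

\subsection{Definitions}
Let $X$ be a connected projective manifold with a morphism $f:X\to S$. Suppose that $p_0:=c_1(X)$ is nonnegative on admissible classes. We allow a torus $\T'$ to act, which is either trivial or $\C^*$. Its equivariant parameter is $\nu$, with $\nu=0$ in the trivial case. Put $H=H^*(X)$, and choose homogeneous lifts to identify $H_X$ with $H[\nu]$.

Let $k\supset\C$ be a field and $\Lambda=k[[x_1,\ldots,x_\rho]]$. Give $\Lambda$ degree zero, and give $\nu$, $z$ and a new variable $y$ degree one. The degree of an operator on $H$ is the amount by which it raises degrees. A series {\em has degree $\geq d$} if all its terms do. Write $\partial_i=x_i\partial/\partial x_i$ and $\partial_0=y\partial/\partial y$.

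A {\em mirror map} consists of ample integral classes $p_1,\ldots,p_\rho$ and an element $\gamma\in H\otimes\Lambda[y,\nu]$ of degree one that vanishes at $x=0$. The substitution
$$
Q^\beta=y^{p_0\cdot\beta}x^{p\cdot\beta},\qquad x^{p\cdot\beta}:=\prod_{i\geq1}x_i^{p_i\cdot\beta},\qquad \tau=\gamma
$$
gives a CohFT $\Omega^\gamma$ and operators
$$
\nabla^\gamma_i=z\partial_i+(p_i+\partial_i\gamma)*,\qquad 0\leq i\leq\rho.
$$
Suppose that the $H^2$-part of $\gamma$ is $\sum\gamma_i(x)p_i$. By the divisor equation, $\Omega^\gamma$ is then the theory at $\tau=0$, written in the coordinates $x$ defined by $q_i=x_ie^{\gamma_i(x)}$. The variable $y$ only records the grading, and may be set to $1$.

Let $G$ be a gauge with coefficients in $\Lambda[y,\nu,z]$, homogeneous of degree zero. Then $G1=I_0\cdot1$ for a unit $I_0\in\Lambda$.

\begin{defn}\label{def_model}
Let $K\subset\Lambda$ be a subring. Such a gauge $G$ is a {\em model over $K$} if it is unitary and
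$$
G\inv\nabla^\gamma_iG=z\partial_i+A_i,\qquad \eta^G,\qquad \Omega^{\alg}_{g,n}:=I_0^{2-2g-n}G^*\Omega^\gamma_{g,n}
$$
have coefficients in $K[y,\nu,z]$, for all $i$ and all $2g-2+n>0$.

Let $k=\C$. The model is {\em algebraic} if $K$ is the coordinate ring of an affine \'etale neighborhood of $0\in\C^\rho$. It is {\em rational} if $K=\C[x,1/\delta]$ for a polynomial $\delta$ with $\delta(0)\neq0$.
\end{defn}

\subsection{Consequences}

\begin{prop}\label{prop_cons}
Let $\T'$ be trivial, and suppose that $X$ has an algebraic model.
\begin{enumerate}
\item {\em (Picard-Fuchs equations.)} The matrix
$$
\mathbf L=x^{p/z}y^{p_0/z}L(\gamma,z)G
$$
solves the system $z\partial_i\mathbf L=\mathbf LA_i$, which has algebraic coefficients. The column $\mathbf L1$ is $I_0$ times the $J$-function of $X$ along the mirror map.
\item {\em (Feynman rule.)} $\Omega^\gamma_{g,n}=I_0^{2g-2+n}(G\inv)^*\Omega^{\alg}_{g,n}$. So the coefficients of all $\Omega^\gamma_{g,n}$ lie in the ring generated over $K[y]$ by the finitely many coefficients of $G$ and $G\inv$.
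\item The series $\gamma$, $G$ and all $\Omega^\gamma_{g,n}$ converge on one neighborhood of $x=0$.
\end{enumerate}
\end{prop}
\pf (1) follows from \eqref{eq_L}, and (2) from $(G\inv)^*G^*=id$.

For (3), put $\Phi=L(\gamma,z)G$, $A=\sum_{i\geq1}A_i$ and $\bar p=\sum_{i\geq1}p_i$. Let a subscript $m$ denote the part of order $m$ in $x$. By (1),
$$
zm\Phi_m+\bar p\Phi_m-\Phi_mA_{(0)}=\sum_{j<m}\Phi_jA_{(m-j)}.
$$
Here $A_{(0)}$ is conjugate to $\bar p$, hence nilpotent. For $|z|$ near $1$ and $y$ bounded, the operator on the left has an inverse of norm $O(1/m)$. So $\Phi$ converges by the method of majorants.

Now $\Phi=L\cdot G$ is a Birkhoff factorization on $|z|=1$, and $L=1$ at $x=0$. Nearby loops have a unique such factorization, and it depends holomorphically on the loop. The factorization is also unique as a series in $x$. Hence $L$ and $G$ converge, and so does $\gamma$, the coefficient of $1/z$ in $L1$. The last claim follows from (2). q.e.d.

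\vskip 0.2in
\begin{center}{\bf Part II. The localization formula}\end{center}

\section{Localization in all genera}\label{sec_loc}

\subsection{The formula}
Let $\T\times\T'$ act on an orbifold $W$, where $\T=\C^*$ has parameter $\lambda$. Set
$$
R=\C[\lambda][[\nu,Q,\tau]]\subset R'=\C[\lambda^{\pm1}][[\nu,Q,\tau]].
$$
Let $\mk m\subset R'$ be the closed ideal generated by the $\tau^a$ and the $Q^\beta$ with $\beta\neq0$. Since $W$ is proper, $\Omega$ has coefficients in $R$.

Let $F$ be a component of $W^\T$. Denote by $H_F,\eta_F,\Omega^F,L^F$ the theory of $F$ twisted by the inverse equivariant Euler class of its normal bundle $N_F$ (\cite{T}, \cite{CCIT}). Rational functions of $z$ are expanded at $z=0$.

\begin{prop}\label{prop_loc}
There are elements $\tau_F\in H_F\otimes\mk m$ and a gauge $\Psi=(\Psi_F):H_W\to\bigoplus H_F$ over $R'[[z]]$, equal to the restriction map modulo $\mk m$, such that
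\begin{enumerate}
\item $L(\tau,z)a|_F=L^F(\tau_F,z)\Psi_F(z)a$;
\item $\Psi$ is unitary, the pull-back of $\bigoplus\eta_F$ is $\eta$, and
$$
\Omega=\Psi^*\Big(\bigoplus_F\Omega^F_{\tau_F}[v_F]\Big),\qquad v_F=z-z\Psi_F(-z)1.
$$
\end{enumerate}
\end{prop}
\pf We apply virtual localization (\cite{GP}, \cite{CKL}) for $\T$. Call a component of a fixed stable map {\em moving} if it is not mapped into $W^\T$. It is rational and has at most two special points, where its tangent weights are nonzero. A {\em vertex} is a connected component of the union of the other components.

A node between a vertex and a moving component has a smoothing parameter of nonzero weight, so it persists in the fixed locus. Cutting it writes the fixed locus as a fiber product over the inertia stack of some $F$. By the normalization sequence the localization contribution splits accordingly, with the factor $1/(-\psi-\psi')$ at the node. A vertex contributes the twisted virtual class of $F$. We never cut a node between two moving components, so the moving parts need no further description.

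\v\noindent{\em Step 1. Genus zero.} Consider
$$
J=-zL(\tau,-z)1=-z+\tau+\sum\frac{Q^\beta}{m!}\Big\langle\frac{\phi_a}{-z-\psi},\tau,\ldots,\tau\Big\rangle_{0,m+1,\beta}\phi^a.
$$
Let $\epsilon_F(z)$ be the sum of $\tau|_F$ and the contributions to $J|_F$ in which the first marking lies on a moving component. It is a power series in $z$ with coefficients in $\mk m$.

In the remaining contributions the first marking lies on a vertex in $F$. Cutting the nodes of this vertex gives the twisted correlators of $F$ with insertions $\epsilon_F(\psi)$. Hence $J|_F$ is the point of Givental's cone of the twisted theory that lies over $-z+\epsilon_F$.

The tangent space of the cone at this point is $L^F(\tau_F,-z)H_F[[z]]$ for a unique $\tau_F\in H_F\otimes\mk m$ (\cite{G3}, \cite[Appendix B]{CCIT}). It contains $\partial_aJ|_F=L(\tau,-z)a|_F$. This defines $\Psi_F$ and proves (1). Put $\mathcal S=L^F(\tau_F,-z)\inv=1+O(1/z)$, and let $[\ ]_+$ denote the part with nonnegative powers of $z$. Since $[\mathcal Sz1]_+=z+\tau_F$, we get
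\begin{equation}\label{eq_legs}
[\mathcal S\,\partial_a\epsilon_F]_+=\Psi_F(-z)a,\qquad [\mathcal S(\epsilon_F-\tau_F)]_+=v_F.
\end{equation}

\v\noindent{\em Step 2. The graph sum.} Now consider a fixed map contributing to $\Omega_{g,n}$. Keep the vertices that $st$ does not contract to points. The rest of the curve consists of trees of rational curves, attached along moving components. There are three kinds.
\begin{itemize}
\item Trees attached once, carrying none of the first $n$ markings. Together with the extra markings on the vertex, they give insertions $\epsilon_F(\psi)$.
\item Trees attached once, carrying the $i$-th marking. Together with the case where this marking is on the vertex, they give $\partial_{a_i}\epsilon_F(\psi)$.
\item Trees attached twice. They give a symmetric bivector in $\psi,\psi'$, independent of the rest of the curve.
\end{itemize}
So $\Omega_{g,n}$ is a sum over stable graphs of twisted descendant classes.

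At each vertex write $\epsilon_F=\tau_F+(\epsilon_F-\tau_F)$. We use the ancestor-descendant relation (\cite{KM}): in the presence of background insertions $\tau_F$, a descendant insertion $b(\psi)$ equals the insertion $[\mathcal Sb]_+(\bar\psi)$, where $\bar\psi$ is pulled back from the moduli space of curves. It holds for classes, because $\psi-\bar\psi$ is the divisor on which the marking lies on a contracted rational tail.

By \eqref{eq_legs}, the insertions $\epsilon_F-\tau_F$ become $v_F(\bar\psi)$. Since $v_F$ is divisible by $z$, the classes $\bar\psi$ at the other points may be replaced by their pull-backs under the map that forgets these insertions. Thus $\Omega$ is the graph sum with vertices $\bigoplus\Omega^F_{\tau_F}[v_F]$, legs $\Psi(-\psi)$, and some symmetric bivector $V(\psi,\psi')$ on the edges.

\v\noindent{\em Step 3. The edges.} Restrict $\Omega_{0,2l}$ to a boundary divisor $\om_{0,l+1}\times\om_{0,l+1}$. By the excess intersection formula, we get two graph sums joined by the bivector $\bigoplus\eta_F\inv-(\psi+\psi')V$. By the splitting axiom for $\Omega$, we get the same sums joined by $(\Psi(-\psi)\otimes\Psi(-\psi'))\eta\inv$.

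Suppose that the difference of these bivectors is nonzero, and let $D_m$ be its lowest homogeneous part in $\psi,\psi'$. Take $l\geq m+2$. On each side insert one arbitrary class and $l-1$ units, and look at cohomological degree $m$. We find that $D_m$ is killed by two bilinear forms that are congruent to $\bigoplus\eta_F$ modulo $\mk m$. These forms are perfect, and the monomials $\psi^i\psi'^{m-i}$ are linearly independent on the divisor. So $D_m=0$, a contradiction.

The two bivectors are therefore equal. Setting $\psi'=-\psi$ gives unitarity, and then $V$ is \eqref{eq_edge}. q.e.d.

\v By (1) and \eqref{eq_L}, $\Psi_F$ carries the quantum connection of $W$ to the operators
$$
z\partial_a+(\partial_a\tau_F)*,\qquad z\partial^Q_p+(p|_F+\partial_p^Q\tau_F)*,
$$
where $*$ is now the twisted product at $\tau_F$. Set $z=0$. Since $\Psi_F(0)1$ is invertible, we obtain
\begin{equation}\label{eq_hom}
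\begin{gathered}
\Psi_F(0)a=(\partial_a\tau_F)*\Psi_F(0)1,\qquad
\partial_{a*b}\tau_F=\partial_a\tau_F*\partial_b\tau_F,\\
\partial_p\tau_F=p|_F+\partial^Q_p\tau_F.
\end{gathered}
\end{equation}

\subsection{Leading terms}
Let $X$ be a fixed component with trivial isotropy groups. Let $p_0$ be an integral class on $W$ that is nonnegative on admissible classes and restricts to $c_1(X)$. From now on $Q^\beta$ has degree $p_0\cdot\beta$, while $\lambda$ and the $\tau^a$ have degree zero. Decompose $N_X=\bigoplus N_j$ by $\T$-weights, and put
$$
e_0=\prod_j(j\lambda)^{\mathrm{rank}\,N_j},\qquad e(\beta)=\prod_j(j\lambda)^{c_1(N_j)\cdot\beta}.
$$

\begin{lemma}\label{lem_deg}
The twisted class $\Omega^X_{\tau_X}(a_1,\ldots,a_n)$ of genus $g$ has degree at least $\sum\deg a_i+(g-1)\dim X$. Its part of this degree is $e_0^{g-1}$ times the untwisted class, with $Q^\beta$ replaced by $Q^\beta/e(\beta)$ and $\tau_X$ replaced by its part of degree one.

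Likewise $\eta_X$ has leading part $e_0\inv$ times the untwisted pairing, and the twisted product $a*b$ has degree $\geq\deg a+\deg b$.
\end{lemma}
\pf By Riemann-Roch, the twisting class is $e_0^{g-1}e(\beta)\inv$ plus terms of positive degree. Inserting a class of degree less than one gives zero, since its push-forward along the universal curve has negative degree. Inserting a term of $\tau_X$ of degree $d\geq1$ raises the degree by $d-1$. The lemma now follows from the virtual dimension formula. q.e.d.

\vskip 0.2in
\begin{center}{\bf Part III. Descent to a fixed component}\end{center}

\section{A normal form}\label{sec_normal}

Let $H=H^*(X)$ and let $p$ be an ample class. Let $\mk g$ be the graded space of parity preserving endomorphisms of $H$, and $\mk n$ its part of negative degree. By hard Lefschetz and the representation theory of $\mk{sl}_2$, the map $\ad p$ is injective on $\mk n$. Fix a linear map $\pi:\mk g\to\mk n$ of degree $-1$ with $\pi\circ\ad p=id$ on $\mk n$.

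Write $w=(y,\nu,z)$, and let $J$ denote a multi-index. We consider operators
$$
z\partial_1+A,\qquad A=\sum A_Jw^J\in\mk g\otimes\Lambda[[w]],
$$
such that $A_0$ has degree $\geq1$ and its part of degree one is $p$ modulo $x$. Then $\pi\circ\ad A_0$ is invertible on $\mk n\otimes\Lambda$, and its inverse does not lower degrees. We call the operator {\em normal} if $\pi(A_J)=0$ for all $J\neq0$.

\begin{lemma}\label{lem_normal}
\begin{enumerate}
\item There is a unique $h=1+\sum_{J\neq0}h_Jw^J$ with $h_J\in\mk n\otimes\Lambda$ such that $h\inv(z\partial_1+A)h$ is normal. It is defined over every $\partial_1$-stable $\C$-subalgebra over which $A$ is defined and $\pi\circ\ad A_0$ is invertible.
\item If $A$ has degree $\geq1$, then $h$ has degree $\geq0$. Its part of degree zero is the solution of (1) for the part of $A$ of degree one.
\item Suppose that $z\partial_1+A$ is normal and $A$ has degree $\geq1$. Let $h\equiv1$ modulo $w$ be any gauge such that $h\inv(z\partial_1+A)h$ is normal. Then $h-1$ has degree $\geq1$.
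\end{enumerate}
\end{lemma}
\pf Write $h\inv(z\partial_1+A)h=z\partial_1+A'$. Then
\begin{equation}\label{eq_rec}
A'_J=A_J+[A_0,h_J]+r_J.
\end{equation}
Here $r_J$ involves only those $h_{J'}$ with $0<|J'|<|J|$, and each of its terms contains one of them or its derivative. The equation $\pi(A'_J)=0$ determines $h_J$ recursively, which proves (1).

In (2), induction shows that $A_J+r_J$ has degree $\geq1-|J|$. So $h_J$ has degree $\geq-|J|$. The second claim follows by taking lowest parts, since $\pi$ is homogeneous.

For (3), assume that $h_{J'}$ has degree $\geq1-|J'|$ whenever $0<|J'|<|J|$. Then $r_J$ has degree $\geq2-|J|$. By \eqref{eq_rec}, $\pi[A_0,h_J]$ has degree $\geq1-|J|$. If the lowest part of $h_J$ had degree $m\leq-|J|$, it would lie in $\mk n\otimes\Lambda$. Then $\pi[A_0,h_J]$ would have a nonzero part of degree $m$, which is impossible. q.e.d.

\section{The descent theorem}\label{sec_descent}

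\subsection{The set-up}
Let $K\subset\Lambda=k[[x]]$ be a Noetherian $k$-algebra that contains the $x_i$ and is stable under the $\partial_i$. Suppose that $(x)\subset K$ is a maximal ideal with completion $\Lambda$. To {\em shrink} $K$ is to invert an element outside $(x)$. By faithful flatness, any finite subset of $\mathrm{Frac}(K)\cap\Lambda$ lies in $K$ after shrinking.

Let $W$, $X$ and $p_0$ be as in Lemma \ref{lem_deg}, and let $p_1,\ldots,p_\rho$ be ample integral classes on $W$. We specialize $\lambda$ to an element of $k^*$, and set
$$
Q^\beta=c(\beta)\,y^{p_0\cdot\beta}x^{p\cdot\beta},\qquad\tau=\sigma.
$$
Here $c(\beta)\in k^*$ is multiplicative in $\beta$, and $\sigma$ is an even class with coefficients in $(x)\Lambda[[y,\nu]]$. The quantum connection of $W$ gives operators $\nabla_i=z\partial_i+(p_i+\partial_i\sigma)*$. The map $\Psi_X$ carries them to
$$
\nabla_i^X=z\partial_i+(p_i|_X+\partial_i\tau_X)*.
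$$
Let $\kappa_i\in\Lambda$ be the part of degree zero of $p_i|_X+\partial_i\tau_X$.

\begin{assumption}\label{assume}
\begin{enumerate}
\item There is a unitary gauge $G_W$ over $\Lambda[[w]]$ such that $G_W\inv\nabla_iG_W$, $\eta^{G_W}$, $G_W\inv1$ and $G_W^*\Omega$ have coefficients in $K[[w]]$.
\item $c(\beta)=e(\beta)$ for admissible classes in $X$.
\item The $\T$-weight of $p_1$ on $X$ differs from its weights on the other fixed components.
\item $\kappa_1\in K$.
\end{enumerate}
\end{assumption}

Let $\gamma$ be the part of $\tau_X$ of degree one. Together with the $p_i|_X$, it is a mirror map for $X$. By (2) and Lemma \ref{lem_deg}, the operator $\nabla^X_i-\kappa_i$ has degree $\geq1$ and leading part $\nabla_i^\gamma$.

Let $P\subset H\otimes\Lambda$ be the $K$-span of the columns of $\Psi_XG_W|_{w=0}$. Let $C\equiv1$ modulo $x$ be a parity preserving matrix whose columns lie in $P$. Such matrices exist, because $\Psi_XG_W$ is onto. There is a unique Gauss decomposition
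\begin{equation}\label{eq_gauss}
C\,\mathbf n=\Phi_0,\qquad\mathbf n\in1+\mk n\otimes\Lambda,\qquad\Phi_0\mbox{ of degree }\geq0.
\end{equation}
Let $G_0$ be the part of $\Phi_0$ of degree zero, and let $\upsilon\in\Lambda$ be that of $\Psi_X1$.

\subsection{The theorem}

\begin{theorem}\label{thm_descent}
Under Assumption \ref{assume}, after shrinking $K$, there is a model $G$ of $X$ over $K$ for the mirror map $\gamma$, and $\upsilon/I_0\in K^*$. If $\gamma$ and $G_0$ have coefficients in $\C[[x]]$, then so does $G$.
\end{theorem}
\pf We shrink $K$ finitely many times below. Put $\Theta=\Psi G_W$ and $G_W\inv\nabla_1G_W=z\partial_1+A$.

\v\noindent{\em Step 1. The summand of $X$ is defined over $K$.} Let $\Pi=\Theta\inv\circ pr_X\circ\Theta$, where $pr_X$ projects $\bigoplus H_F$ to $H_X$. It commutes with the connection, so
\begin{equation}\label{eq_proj}
z\partial_1\Pi+[A,\Pi]=0,\qquad\Pi^2=\Pi.
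\end{equation}
The operator $A_0-\kappa_1$ is nilpotent on the image of $\Pi_0$, by Lemma \ref{lem_deg}. It is invertible on the kernel of $\Pi_0$, as one sees modulo $x$ from assumption (3). So $\Pi_0$ is the projection to a generalized eigenspace of $A_0$. By assumption (4) it is defined over $\mathrm{Frac}(K)$, hence over $K$.

For $J\neq0$, the equations \eqref{eq_proj} express $[A_0,\Pi_J]$ and $\Pi_0\Pi_J+\Pi_J\Pi_0-\Pi_J$ in lower terms. The second expression determines the diagonal blocks of $\Pi_J$. The first determines the off-diagonal blocks, on which $\ad A_0$ is invertible. Thus $\Pi$ is defined over $K[[w]]$.

After shrinking, the image and kernel of $\Pi$ are free, and $C$ is a basis of $P\cong\mathrm{Im}\,\Pi_0$.

\v\noindent{\em Step 2. The degree filtration is defined over $K$.} On $H\otimes\Lambda$, the operator corresponding to $A_0-\kappa_1$ has degree $\geq1$, and its leading part is $p_1$ modulo $x$. By hard Lefschetz, the filtration of $H\otimes\mathrm{Frac}(\Lambda)$ by degree is the monodromy weight filtration of this nilpotent operator. So this filtration is defined over $\mathrm{Frac}(K)$ in the basis $C$. It determines $\mathbf n$ in \eqref{eq_gauss}. Hence $\mathbf n$ is defined over $K$, and $\Phi_0$ is a basis of $P$.

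\v\noindent{\em Step 3. The filtration extends to all orders in $w$.} Lift this basis to a frame $\mathbf e$ of $\mathrm{Im}\,\Pi$ over $K[[w]]$, and put $\Phi=\Psi_XG_W\mathbf e$. The operators $\Phi\inv\nabla^X_i\Phi$ have coefficients in $K[[w]]$. By Lemma \ref{lem_normal}(1), we may change $\mathbf e$ over $K[[w]]$ so that $\Phi\inv(\nabla^X_1-\kappa_1)\Phi$ is normal.

On the other hand, $\Phi_0\inv(\nabla_1^X-\kappa_1)\Phi_0$ has degree $\geq1$. By Lemma \ref{lem_normal}(2), it is made normal by some $h$ of degree $\geq0$. By Lemma \ref{lem_normal}(3), $h\inv\Phi_0\inv\Phi-1$ has degree $\geq1$.

Therefore $\Phi$ has degree $\geq0$. Its part of degree zero is $G=G_0h'$, where $h'$ normalizes $G_0\inv\nabla_1^\gamma G_0$. In particular $G$ is defined over $\C[[x]]$ if $\gamma$ and $G_0$ are.

\v\noindent{\em Step 4. Unitarity.} The matrix $B(z)$ of the form $\eta_X(\Phi(-z)\,\cdot\,,\Phi(z)\,\cdot\,)$ has coefficients in $K[[w]]$, by Proposition \ref{prop_loc}(2). The series $Y=B(0)\inv B(z)$ satisfies $Y(-z)^tB(0)=B(0)Y(z)$. So replacing $\mathbf e$ by $\mathbf eY^{-1/2}$ changes $B(z)$ to $B(0)$.

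By Lemma \ref{lem_deg}, $Y$ has degree $\geq0$. Its leading part is given by the same formula, with $G$ and the untwisted pairing. So the conclusions of Step 3 on degrees and coefficients survive, and now $\Phi$ and $G$ are unitary. In the same way we choose a unitary frame $\mathbf e'$ of $\ker\Pi$ over $K[[w]]$.

Taking leading parts, we see that $G\inv\nabla_i^\gamma G$ and $\eta^G$ have coefficients in $K[w]$. The vector $\Pi G_W\inv1$ is defined over $K[[w]]$, and it corresponds to $\Psi_X1$. Its part of degree zero in the frame $\mathbf e$ is $\upsilon/I_0$. This is a unit of $\Lambda$, so it lies in $K^*$ after shrinking.

\v\noindent{\em Step 5. Higher genus.} The image and kernel of $\Pi$ are orthogonal, so $(\mathbf e,\mathbf e')$ is a unitary gauge. The classes $(\mathbf e,\mathbf e')^*G_W^*\Omega$ have coefficients in $K[[y,\nu]]$, since graph sums are finite. The gauge $\Theta\circ(\mathbf e,\mathbf e')$ is block diagonal, with block $\Phi$ on $H$. By Proposition \ref{prop_loc}(2), for $n\geq1$ and insertions from $H$, these classes equal
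$$
\Phi^*\big(\Omega^X_{\tau_X}[v_X]\big)_{g,n}.
$$

We compute the part of lowest degree, which is $\sum\deg a_i+(g-1)\dim X$. The vector $v_X$ has degree $\geq1$ and leading part $(1-\upsilon)z$. By the dilaton equation, translation by this leading part multiplies a vertex by $\upsilon^{2-2g-n}$. The legs and edges have as leading parts those of $G$, with a factor $e_0$ on each edge. By Lemma \ref{lem_deg}, the result is
$$
e_0^{g-1}\upsilon^{2-2g-n}G^*\Omega^\gamma_{g,n}.
$$
Since $e_0$ and $\upsilon/I_0$ are units of $K$, the class $\Omega^{\alg}_{g,n}$ is defined over $K[y,\nu]$ for $n\geq1$.

Finally, $\Omega^{\alg}_{g,n}=I_0^{2-2g}(G/I_0)^*\Omega^\gamma_{g,n}$, and $G/I_0$ fixes $1$. So $\pi^*\Omega^{\alg}_{g,0}=\Omega_{g,1}^{\alg}(1)$, and the case $n=0$ follows from the injectivity of $\pi^*$. q.e.d.

\vskip 0.2in
\begin{center}{\bf Part IV. Algebraicity}\end{center}

\section{The master space}\label{sec_W}

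Let $f:X\to S$ be as in \S\ref{sec_model}, and suppose that $-K_X$ is nef and big over $S$. If $\T'$ is nontrivial, we assume that $S$ is a point. By Kodaira's lemma, there are an integer $m\geq0$, an effective divisor $E$ and a class $\alpha_S$ pulled back from $S$ such that
\begin{equation}\label{eq_kodaira}
\alpha=(m+1)c_1(X)-E+\alpha_S\quad\mbox{is ample.}
\end{equation}
We may take $E$ to be $\T'$-invariant, since $\T'$ has a fixed point in $|E|$. Put $U=X-E$.

Let $N$ be the total space of $\mathcal O(-E)$, and let $\T$ act on its fibers with weight one. The inclusion $\mathcal O(-E)\subset\mathcal O$ defines a function $s:N\to\C$.

Compactify $N$ to a $\PP^1$-bundle over $X$. Then blow up equivariantly, with centers over the section at infinity. In this way we obtain a projective manifold $W_1\supset N$ such that $s$ extends to a morphism to $\PP^1$, and $W_1-N=Y_1\cup\cdots\cup Y_b$ is a simple normal crossing divisor. Let $pr:W_1\to X$ be the projection.

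Put $r=2\dim X+4$. Define $W$ to be the stack obtained from $W_1$ by taking an $r$-th root of each $Y_i$ (\cite{Ca}, \cite{AGV}). It carries an action of $\T\times\T'$. Admissibility on $W$ refers to the morphism
$$
(f\circ pr,s):W\to S\times\PP^1.
$$
Put $p_0=pr^*c_1(X)$, and identify $X$ with the zero section of $N$.

\begin{lemma}\label{lem_W}
\begin{enumerate}
\item $X$ is a fixed component, disjoint from the $Y_i$. The weight of an ample class on $X$ differs from its weights on the other fixed components.
\item No admissible curve with $p_0\cdot\beta=0$ meets $U\subset X$.
\item There are $c_i\in\Q$ such that, for $\omega=c_1(W)+\sum c_iY_i$, the class $\omega+mp_0+\alpha_S$ is ample.
\item There are twisted sector classes $\theta_i$ of degree $1/r$ with $\theta_i^r=[Y_i]$ in the equivariant Chen-Ruan ring.
\end{enumerate}
\end{lemma}
\pf (1) All normal weights along $X$ are positive. So $X$ is the unique fixed component at which the moment map takes one of its extreme values.

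(2) Let $\Sigma$ be an irreducible admissible curve with $p_0\cdot\Sigma=0$. If $pr(\Sigma)$ is a curve, then $E\cdot pr(\Sigma)<0$ by \eqref{eq_kodaira}, so $pr(\Sigma)\subset E$. If $pr(\Sigma)$ is a point and $\Sigma$ meets $U$, then $\Sigma$ is the closure of a fiber of $N$ over $U$. But $s$ is not constant on such a fiber.

(3) By construction, $W_1$ has an ample $\Q$-divisor that differs from $pr^*\alpha$ by a combination of the $Y_i$. Also, $c_1(W)$ differs from $pr^*(c_1(X)-E)$ by such a combination, since the two agree on $N$.

(4) Take the unit class of the sector of age $1/r$ along $Y_i$. For $j<r$, its $j$-th power is a nonzero multiple of the unit class of the sector of age $j/r$. Its $r$-th power is then a nonzero multiple of $[Y_i]$. Rescale. q.e.d.

\section{The rational model}\label{sec_main}

We use the notations of \S\ref{sec_loc} for this $W$. Let $\mk y_j\subset R'$ be the ideal of series of degree $\geq j$. Write $\tau_X=\sum\tau_X^\alpha\chi_\alpha$, where $\{\chi_\alpha\}$ is a homogeneous basis of $H$.

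\subsection{A contracting vector field}

\begin{lemma}\label{lem_U}
Modulo $\mk y_1$, we have $\tau_X|_U=\tau|_U$ and $\Psi_X1|_U=1$.
\end{lemma}
\pf By Lemma \ref{lem_W}(2), only constant maps contribute over $U$ modulo $\mk y_1$. So Proposition \ref{prop_loc}(1) becomes $e^{\tau/z}=e^{\tau_X/z}\Psi_X1$ on $U$. The series $\Psi_X1$ has no negative powers of $z$, and the lemma follows. q.e.d.

\v Let $\mathcal E$ be the derivation of $R'$ with
$$
\mathcal E\lambda=\lambda,\quad\mathcal E\nu=\nu,\quad\mathcal EQ^\beta=(c_1(W)\cdot\beta)Q^\beta,\quad\mathcal E\tau^a=(1-\deg\phi_a)\tau^a.
$$
The dimension axiom gives $\mathcal E\tau_X^\alpha=(1-\deg\chi_\alpha)\tau_X^\alpha$. Define
\begin{equation}\label{eq_xi}
\xi=\mathcal E+\sum_ic_i\Big(\partial^Q_{Y_i}+\partial_{\theta_i^{*r}-[Y_i]}\Big).
\end{equation}
Here $\theta_i^{*r}$ is the $r$-th power in the big quantum product of $W$.

By Lemma \ref{lem_W}(4), $\theta_i^{*r}-[Y_i]$ has coefficients in $\mk m\cap R$. So $\xi$ preserves $R$, $\mk m$ and each $\mk y_j$. It commutes with $\mathcal E$, because $\theta_i^{*r}$ is homogeneous like a divisor class. Moreover
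\begin{equation}\label{eq_weights}
\xi\lambda=\lambda,\qquad\xi\nu=\nu,\qquad\xi Q^\beta=(\omega\cdot\beta)Q^\beta.
\end{equation}
By Lemma \ref{lem_W}(3), the last weight is positive for every admissible $\beta\neq0$ with $p_0\cdot\beta=0$.

The next lemma is the reason for taking roots.

\begin{lemma}\label{lem_xi}
$\xi\tau_X^\alpha\equiv(1-\deg\chi_\alpha)\tau_X^\alpha$ modulo $\mk y_2$.
\end{lemma}
\pf Since $[Y_i]|_X=0$, the formulas \eqref{eq_hom} give
$$
(\xi-\mathcal E)\tau_X=\sum_ic_i(\partial_{\theta_i}\tau_X)^{*r}.
$$
The class $\theta_i$ restricts to zero on $U$. By Lemma \ref{lem_U}, $\partial_{\theta_i}\tau_X$ has no part of degree zero, so it has degree $\geq1/2$. By Lemma \ref{lem_deg}, its $r$-th power has degree $\geq\dim X+2$. The degrees in $H$ are at most $\dim X$, so this power has coefficients in $\mk y_2$. q.e.d.

\subsection{An invariant slice}

\begin{lemma}\label{lem_slice}
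There are $u_j\in\mk m\cap R$ of pure parity and numbers $d_j\in\C$ such that $R=\C[\lambda][[\nu,Q,u]]$, with the following property. Give $\lambda,\nu,Q^\beta,u_j$ the weights $1,1,\omega\cdot\beta,d_j$. Then $\tau_X^\alpha$ is homogeneous of weight $1-\deg\chi_\alpha$ modulo $\mk y_2$.
\end{lemma}
\pf Filter $R'$ by the sum of the order in $\nu$, the order in $\tau$, and the degree of $\beta$ against an ample class. The derivation $\xi$ preserves this filtration. In each quotient the eigenspaces of $\mathcal E$ are finite dimensional, so $\xi$ is locally finite there.

The semisimple parts of $\xi$ on these quotients define a continuous derivation $\xi_s$ that commutes with $\mathcal E$. It preserves $R$, $\mk m$ and $\mk y_2$, and it agrees with $\xi$ on eigenvectors. So \eqref{eq_weights} and Lemma \ref{lem_xi} hold for $\xi_s$.

Consider the map from $\mk m\cap R$ to the span of the $\tau^a$ that sets $\lambda=\nu=Q=0$ and takes the linear part. Its kernel is stable under $\xi_s$ and $\mathcal E$. Choose common eigenvectors $u_j$ of $\xi_s$ and $\mathcal E$ that map to a basis, and let $\xi_su_j=d_ju_j$.

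At $\nu=Q=\tau=0$, the Jacobian $\partial u/\partial\tau$ is a matrix over $\C[\lambda]$. It is homogeneous for $\mathcal E$ and invertible modulo $\lambda$, hence invertible. So the $u_j$ are coordinates, and $\xi_s$ is diagonal in them. q.e.d.

\v The equations $u=0$ define an even class $\tau=\sigma$. Its coefficients lie in $\C[\lambda][[\nu,Q]]$ and vanish at $Q=0$.

\subsection{The main theorem}
Let $t$ be a variable, and put
$$
k=\C((t)),\qquad K=\C[[t,tx_1,\ldots,tx_\rho]][t\inv]\subset\Lambda=k[[x]].
$$
This ring satisfies the conditions of \S\ref{sec_descent}. Note that $K\subset\C[x]((t))$.

\begin{lemma}\label{lem_rat}
For each nonzero $\Delta\in K$ there is a polynomial $\delta$ with $\delta(0)\neq0$ such that $K[1/\Delta]\cap\C[[x]]\subset\C[x,1/\delta]$.
\end{lemma}
\pf Let $\delta_1\in\C[x]$ be the lowest nonzero coefficient of $\Delta$ as a series in $t$. Suppose that $h\in\C[[x]]$ and $\Delta^jh\in K$. Comparing the lowest coefficients in $t$ gives $\delta_1^jh\in\C[x]$. So $h$ is a rational function. It is regular at $0$, since it is a power series. Take $\delta$ to be the product of the irreducible factors of $\delta_1$ that do not vanish at $0$. q.e.d.

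\begin{theorem}\label{thm_main}
Let $X$ be a connected projective manifold, and $f:X\to S$ a morphism to a projective variety such that $-K_X$ is nef and big over $S$. Then the Gromov-Witten theory of the curves contracted by $f$ has a rational model with $I_0=1$.

The classes $p_1,\ldots,p_\rho$ of the mirror map form a basis of $\NS(X)_\Q$, and the $H^2$-part of $\gamma$ lies in their span. So the mirror map is an invertible change of variables $q_i=x_ie^{\gamma_i(x)}$.

If $S$ is a point, the same holds equivariantly for any $\C^*$-action on $X$.
\end{theorem}
\pf The restriction $\NS(W)_\Q\to\NS(X)_\Q$ is onto. By Lemma \ref{lem_W}(3) and the openness of the ample cone, we can choose ample integral classes $p_1,\ldots,p_\rho$ on $W_1$ that restrict to a basis and satisfy
$$
p_1+\cdots+p_\rho=\ell\,(\omega+mp_0+\alpha_S)
$$
for an even integer $\ell>0$. Specialize $\lambda=t^\ell$, $\tau=\sigma$, and
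\begin{equation}\label{eq_spec}
Q^\beta=\lambda^{(\omega-p_0)\cdot\beta}\,y^{p_0\cdot\beta}x^{p\cdot\beta}=(y\lambda^{-m-1})^{p_0\cdot\beta}\prod_{i\geq1}(tx_i)^{p_i\cdot\beta}.
\end{equation}

We check Assumption \ref{assume}. The second form of \eqref{eq_spec} maps $R$ into $K[[y,\nu]]$, so (1) holds with $G_W=1$. On $X$ we have $\omega-p_0=-E$, which gives (2). Lemma \ref{lem_W}(1) gives (3). By Lemma \ref{lem_U}, $\kappa_1$ is the restriction of $p_1+\partial_1\sigma$ to a point at $y=\nu=0$, which gives (4). Lemma \ref{lem_U} also shows that $\upsilon=1$.

Next we show that $\gamma$ and $G_0$ can be taken independent of $t$. By the first form of \eqref{eq_spec}, a monomial $\lambda^a\nu^bQ^\beta$ of weight $d$ and degree $j$ becomes $\lambda^{d-j}$ times a monomial in $x,y,\nu$. The terms of $\tau_X^\alpha$ that enter $\gamma$ have degree $1-\deg\chi_\alpha\leq1$. By Lemma \ref{lem_slice} they have the same weight. So $\gamma$ has coefficients in $\C[[x]]$.

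The vectors $\partial\tau/\partial u_j$ at $u=0$ form a basis of $H_W\otimes K[[y,\nu]]$. By \eqref{eq_hom}, $P$ is spanned by the vectors
$$
M\big(\partial\tau_X/\partial u_j\big)\big|_{u=y=\nu=0},
$$
where $M$ is the twisted product with $\Psi_X1|_{w=0}$. The operator $M-1$ has positive degree and vanishes at $x=0$.

Let $\mu$ be the degree operator on $H$. By Lemma \ref{lem_slice}, $\partial\tau_X^\alpha/\partial u_j$ has weight $1-\deg\chi_\alpha-d_j$ modulo $\mk y_1$. So each vector $\partial\tau_X/\partial u_j$ above is a $k^*$-multiple of $\lambda^{-\mu}C_j$, with $C_j\in H\otimes\C[[x]]$.

The values $C_j(0)$ span $H$, because $\Psi_X$ is onto. Taking $\C$-linear combinations, we get a matrix $C'\equiv1$ over $\C[[x]]$ such that the columns of
$$
C=M\lambda^{-\mu}C'\lambda^{\mu}
$$
lie in $P$. Neither the factor $M$ nor conjugation by $\lambda^\mu$ changes the part of degree zero in the Gauss decomposition. Hence $G_0$ has coefficients in $\C[[x]]$.

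Theorem \ref{thm_descent} now gives a model $G$ over some $K[1/\Delta]$, and $G$ has coefficients in $\C[[x]]$. All the coefficients in Definition \ref{def_model}, as well as $I_0^{\pm1}$, therefore lie in $K[1/\Delta]\cap\C[[x]]$. By Lemma \ref{lem_rat} the model is rational. Dividing $G$ by $I_0$, we may assume that $I_0=1$.

It remains to locate the $H^2$-part of $\gamma$. By Lemma \ref{lem_U}, its restriction to $U$ is the $H^2$-part of $\sigma|_U$ modulo $\mk y_1$. This is a series in $\C[\lambda][[Q]]$ of weight zero without constant term. All its monomials would have positive weight, so it vanishes. Thus the $H^2$-part of $\gamma$ is a combination of the components of $E$. q.e.d.

\section{An application to Calabi-Yau manifolds}\label{sec_cy}

\subsection{Complete intersections}
A projective manifold is {\em weak Fano} if its anticanonical class is nef and big.

\begin{theorem}\label{thm_cy}
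Let $X$ be a weak Fano manifold. Let $D_1,\ldots,D_l$ be smooth nef divisors whose union has simple normal crossings and whose sum is anticanonical. Suppose that $Z=D_1\cap\cdots\cap D_l$ is nonempty and connected. Then the Gromov-Witten theory of $Z$ has an algebraic model.

The classes $p_i$ of its mirror map are linearly independent, and their span contains the image of $\NS(X)_\Q$. In particular, if this image spans $H^2(Z)$, the mirror map is an invertible change of all the Novikov variables of $Z$.
\end{theorem}
\pf Let $V_j$ be the blow-up of $X\times\PP^1$ along $D_j\times0$, with exceptional divisor $E_j$. Let $F_j$ be its fiber over $\infty$, and $F_j'\sim F_j-E_j$ the strict transform of $X\times0$. The fiber product $V$ of the $V_j$ over $X$ is smooth, because the $D_j$ cross normally. We have
$$
-K_V=\sum_j(D_j+F_j-E_j)+\sum_jF_j=\Big(-K_X+\sum_jF_j\Big)+\sum_jF_j'.
$$
The line bundle $\mathcal O(D_j+F_j-E_j)$ is a quotient of $\mathcal O(D_j)\oplus\mathcal O(F_j)$, so it is nef. Thus the first expression is nef and the second is big. Hence $V$ is weak Fano.

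Let $\C^*$ act diagonally on the factors $\PP^1$. The fixed locus of $V_j$ consists of $F_j$, $F_j'$ and a copy of $D_j$. So $Z$ is a fixed component of $V$. For one of the two orientations of the action, its normal bundle is the sum of $\bigoplus\mathcal O(D_j)$ with weight $1$ and a trivial bundle with weight $-1$.

Every other fixed component lies in some $F_j$ or $F_j'$. That divisor has nonzero weight there and weight zero on $Z$. So a generic class in $\NS(V)$ has a weight on $Z$ that differs from all its other weights.

Apply the equivariant form of Theorem \ref{thm_main} to $V$, and set $y=\nu=1$ in the resulting model. Choose positive integer combinations of the classes of its mirror map that restrict to a basis of the image of $\NS(V)_\Q$ in $H^2(Z)$. Take the first combination generic. This choice amounts to a monomial substitution for the variables $x$, and the model stays rational in the new variables.

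We now apply Theorem \ref{thm_descent} to $Z\subset V$. The given $\C^*$ plays the role of $\T$, with $k=\C$, $\lambda=1$ and $p_0=0$. The mirror map of $V$ serves as $\sigma$, and its model as $G_W$. Assumptions (1) and (3) have just been checked. Assumption (2) holds with $c=e=1$.

The series $\kappa_1$ is an eigenvalue of a matrix of rational functions. So it is an algebraic power series, and lies in the coordinate ring $K$ of an \'etale neighborhood of $0$. This gives (4), and the theorem follows. q.e.d.

\subsection{Threefolds}
For a threefold write $F_g=\int_{\om_g}\Omega^\gamma_{g,0}$, $g\geq2$.

\begin{corollary}\label{cor_bcov}
Consider either a threefold $Z$ as in Theorem \ref{thm_cy}, or the exceptional curves of a crepant birational contraction of a smooth projective threefold. Let $K$ be the ring of its model, and set $y=0$.
\begin{enumerate}
\item The Yukawa couplings $I_0^2\,\Omega^\gamma_{0,3}(p_i+\partial_i\gamma,\,p_j+\partial_j\gamma,\,p_l+\partial_l\gamma)$ lie in $K$.
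\item There are finitely many convergent series, the prop\-a\-gators, such that for every $g\geq2$ the series $I_0^{2-2g}F_g$ is a polynomial in them of degree at most $3g-3$, with coefficients in $K$.
\end{enumerate}
In the second case $I_0=1$ and $K$ consists of rational functions.
\end{corollary}
\pf For a crepant birational contraction $f$, the class $-K_X$ is trivial over the base, and every class is big over it. So Theorem \ref{thm_main} applies.

The coupling in (1) is the value at $z=0$ of the pairing of $G1$ with $\nabla^\gamma_i\nabla^\gamma_j\nabla^\gamma_l(G1)$. It is computed from $\eta^G$ and the $A_i$.

For (2), integrate Proposition \ref{prop_cons}(2) with $n=0$. The propagators are the coefficients of the bivector \eqref{eq_edge} for $G\inv$, and a stable graph of genus $g$ has at most $3g-3$ edges. q.e.d.

\v This is the Feynman rule predicted in \cite{BCOV}. The graph without edges contributes the holomorphic ambiguity $\int\Omega^{\alg}_{g,0}\in K$.

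Theorem \ref{thm_main} applies to every projective crepant resolution of an isolated singularity of an affine variety. Indeed, one compactifies the variety, resolves at infinity, and takes the result as $S$. This includes the canonical bundle of every Fano manifold, and in particular all local del Pezzo surfaces. It also includes the spaces $W_k$. For them the computation in \cite{CL} gives
$$
F_g=\frac{k\,|B_{2g}|}{2g\,(2g-2)!}\sum_{d\geq1}d^{2g-3}q^d,\qquad g\geq2,
$$
up to the contribution of constant maps, and these series are already rational in $q$.

\end{document}
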